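\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\OPT}{\mathrm{OPT}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Rejection Is as Powerful as Speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in online scheduling on unrelated machines, extra speed can always be exchanged for rejections. Every online algorithm that uses speed $s$ can be simulated at unit speed so that a $(1-\e)/s$ fraction of the weight is completed, and no job stays in the system for more than $O(s/\e^3)$ times its original flow-time. The weights are arbitrary, and the fraction $1/s$ is optimal. This follows from a guarantee against the offline optimum itself. If each job has an arbitrary non-increasing profit function, then a deterministic online algorithm with no extra speed earns $1-\e$ times the optimal profit, provided its flow-times are discounted by a factor $O(1/\e^2)$. This factor is tight, even for randomized algorithms on one machine. We also give a non-preemptive simulation that preserves the tail of the weighted flow-time distribution, and show that a non-preemptive simulation cannot be job by job.
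\end{abstract}

\section{Introduction}

Suppose jobs arrive over time at a system of $m$ unrelated machines. Job $j$ appears at its release time $r_j$, takes time $p_{ij}$ if it is run on machine $i$, and carries a weight $w_j>0$. If it completes at time $C_j$, its \emph{flow-time} is $F_j=C_j-r_j$. We want flow-times to be small, and there are many ways to make this precise. One can minimize their sum, a norm, or their maximum. One can also give each job a deadline, or a profit that decays as the job waits.

For most of these objectives no online algorithm has a bounded competitive ratio (see, e.g., \cite{GK07,CI98}), and two relaxations are used to get around this. In the \emph{speed augmentation} model of Kalyanasundaram and Pruhs~\cite{KP00}, the algorithm's machines are $1+\e$ times faster than those of the optimum. In the \emph{rejection} model of Choudhury, Das, Garg and Kumar~\cite{CDGK15}, the algorithm may discard an $\e$-fraction of the total weight, while the optimum must complete everything.

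How do the two compare? Choudhury et al.\ solved problems by rejection that no constant speed can solve. They also suggested that, for most problems, speed can be imitated by dropping every $(1/\e)$-th job on each machine. Gupta, Kumar and Li~\cite{GKL18} share the intuition that rejection is the stronger model, but point out that no formal connection is known. The difficulty is that speed removes part of the load in every interval and at every time scale. Rejection must remove whole jobs, chosen online, and its budget is measured in weights that need not be related to either size or urgency. Results in the rejection model have therefore been proved one objective at a time, often by intricate charging arguments.

\subsection{Our Results}

We give the formal connection, in a form that does not mention any objective. A job \emph{departs} when it is completed or rejected. Following~\cite{GKL18}, its \emph{response time} $R_j$ is the time from its release to its departure. Let $W$ be the total weight of all jobs, and let $\e\in(0,1)$ throughout.

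\begin{theorem}[Main Theorem]\label{thm:sim}
Let $\cS$ be any online algorithm that completes all jobs on unrelated machines of speed $s\ge1$, possibly using preemption and migration. There is an online algorithm for unit-speed machines that completes jobs of total weight at least $(1-\e)W/s$ and satisfies
\[
R_j\;\le\;O(s/\e^3)\cdot F_j^{\cS}\qquad\text{for every job } j.
\]
It is preemptive but non-migratory, and it is deterministic if $\cS$ is.
\end{theorem}

In particular, take any monotone, positively homogeneous function of the flow-times. A $(1+\e)$-speed $c$-competitive algorithm for it yields an $O(c/\e^3)$-competitive algorithm that rejects a $2\e$-fraction of the weight. The weights that govern rejection may be chosen independently of the objective. Together with the separations in~\cite{CDGK15}, this shows that rejection is strictly stronger than $(1+\e)$-speed augmentation. The fraction $1/s$ cannot be improved.

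\medskip\noindent
Theorem~\ref{thm:sim} comes from a result that needs no algorithm $\cS$ and competes directly with the offline optimum. Let each job reveal on arrival a bounded non-increasing \emph{profit function} $\pi_j\ge0$, so that completing it with flow-time $F$ is worth $\pi_j(F)$. An algorithm with \emph{slowdown} $D$ is instead credited with $\pi_j(F/D)$. Slowdown makes the jobs more patient, but it adds no processing capacity.

\begin{theorem}[General Profits]\label{thm:profit}
There is a deterministic online algorithm for unit-speed unrelated machines such that, with $D=O(1/\e^2)$,
\[
\sum_{j\text{ completed}}\pi_j(F_j/D)\;\ge\;(1-\e)\cdot\OPT .
\]
Here $\OPT$ is the largest profit of an offline schedule with preemption and migration, and without slowdown. The algorithm dispatches jobs on arrival and never migrates them. Every algorithm with this guarantee needs $D=\Omega(1/\e^2)$, even if it is randomized, there is one machine, and each job has just a value and a deadline.
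\end{theorem}

Without slowdown the competitive ratio of this problem is unbounded, already for randomized algorithms on one machine~\cite{CI98}. The known algorithms that use speed $1+\e$ or assume slack lose at least a constant factor of the profit~\cite{IM16,Ebe24,AKLMNY15}. Theorem~\ref{thm:profit} shows that a constant slowdown removes almost the entire loss, whatever the number of machines and the range of sizes, deadlines and values. It also gives a guarantee for arbitrary job-dependent cost functions (Corollary~\ref{cor:cost}).

\medskip\noindent
Finally we remove preemption. As in~\cite{GKL18}, a non-preemptive algorithm may interrupt a job only by rejecting it. A job-by-job guarantee is now impossible, even offline and even for a small constant fraction of the weight (Theorem~\ref{thm:nplb}). However, the tail of the distribution can be preserved at every threshold simultaneously.

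\begin{theorem}[Non-Preemptive Simulation]\label{thm:np}
For every $\cS$ as in Theorem~\ref{thm:sim}, there is a non-preemptive online algorithm for unit-speed machines that completes weight at least $(1-\e)W/s$ and, for some $D=O(s/\e^4)$, satisfies
\[
\sum_{j:\,R_j>D\tau}w_j\;\le\;O(1/\e)\sum_{j:\,F_j^{\cS}>\tau}w_j\quad\text{for all }\tau\ge0,
\qquad
\max_j w_jR_j\le O(D/\e)\max_j w_jF_j^{\cS}.
\]
\end{theorem}

For example, the known speed-augmented algorithms give a non-preemptive $p/\e^{O(1)}$-competitive algorithm for the weighted $\ell_p$ norm of flow-time on unrelated machines, for each finite $p\ge1$. For $p=1$ this recovers the main theorem of~\cite{GKL18} with a larger exponent. The case $p>1$ was left open there.

\subsection{Our Techniques}

The algorithm for Theorem~\ref{thm:profit} uses weighted flow-time as a currency. Consider a job that is worth $v$ if it finishes within time $\ell$. We let it declare a waiting cost of about $\delta v/\ell$ per unit time, where $\delta\approx\e$. Each machine quotes it a price, namely the increase in total waiting cost that the job would cause there. The job is admitted if it can afford the best quote out of its value $v$.

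These marginal prices come from the greedy flow-time algorithms of Chadha et al.~\cite{CGKM09} and Anand, Garg and Kumar~\cite{AGK12}. In the dual-fitting analysis of~\cite{AGK12}, the prices paid by the jobs add up to the total dual price of machine time. When minimizing flow-time these two terms cancel, which is why that analysis needs extra speed. Our main observation is that when maximizing profit, the same identity makes the analysis nearly lossless. The admitted value splits into the jobs' surpluses and their payments, and these are exactly the two parts of a nearly feasible dual solution. So we admit $1-O(\delta)$ times the optimal profit.

It remains to finish the admitted jobs in time. The total waiting cost is at most the total payment, which is at most the admitted value. By Markov's inequality, only an $O(\e)$-fraction of this value waits longer than $\ell/(\delta\e)$. Here we must work with integral flow-time. Passing through fractional flow-time would cost another factor of $1/\e$ and miss the tight bound.

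For Theorem~\ref{thm:sim} we run $\cS$ in the background and hold each job until $\cS$ completes it. At that moment we know $F_j^{\cS}$, and we submit the job with a deadline proportional to this value. For Theorem~\ref{thm:np} we use the rule of~\cite{LTST16,GKL18} that rejects a running job once too much weight has arrived behind it. We add one step: a job that arrives behind a running job is demoted to the time scale of that job. This stops the delay from spreading to later arrivals.

\subsection{Related Work}

Weighted flow-time has no constant-competitive algorithm on a single machine~\cite{BC09}, even with randomization~\cite{Lin26}. With speed $1+\e$, constant ratios are known for weighted $\ell_p$ norms on unrelated machines for each fixed $p$~\cite{CGKM09,AGK12}, and for maximum weighted flow-time on related machines~\cite{ABFGK13}. For maximum weighted flow-time on unrelated machines, no constant speed suffices~\cite{ABFGK13}.

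In the rejection model, Choudhury et al.\ treated load balancing, maximum weighted flow-time~\cite{CDGK15} and weighted $\ell_p$ norms~\cite{CDK15}, all for restricted assignment and with preemption. Non-preemptive algorithms were given for weighted flow-time, first with extra speed~\cite{LTST16} and then without it~\cite{GKL18,LMTST18}, and for maximum weighted flow-time on related machines~\cite{LMTST19}. The closest precursors of Theorem~\ref{thm:sim} are a remark in~\cite{CDGK15} on imitating the highest-density-first rule, and the single-machine theorem of~\cite{GKL18}, which competes with a faster optimum for weighted flow-time. Each concerns one algorithm or one objective, and ties the rejection weights to that objective.

For general profits on unrelated machines, Im and Moseley~\cite{IM16} gave a $(1+\e)$-speed $O(1/\e^2)$-competitive algorithm. For weighted throughput with windows of length at least $(1+\e)p_{ij}$, Eberle~\cite{Ebe24} obtained the tight ratio $\Theta(1/\e)$. The ratio of Azar et al.~\cite{AKLMNY15} tends to $2$ as the slack grows. These relaxations are formally incomparable with slowdown. Closest in spirit to Theorem~\ref{thm:profit} is Neely's universal scheduling~\cite{Nee10}. It tracks a $T$-slot lookahead policy up to an additive error of order $T/V$ with backlog $O(V)$, for bounded arrivals and a single time scale $T$. Splitting value into surplus and payment is standard in online allocation; see, e.g.,~\cite{FKMMP09}.

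\section{Definitions and Preliminaries}

An instance has finitely many jobs, with sizes $p_{ij}\in(0,\infty]$ that are revealed on arrival. Jobs released at the same time are presented one after another.

A \emph{speed-$s$ schedule} is given by rates $x_{ij}(t)\ge0$ with $\sum_jx_{ij}(t)\le s$ and $\sum_ix_{ij}(t)\le s$. The rate $x_{ij}(t)$ is zero if $t<r_j$ or $p_{ij}=\infty$. Job $j$ completes, and receives no more processing, once $\sum_i\int x_{ij}(t)/p_{ij}\,dt$ reaches $1$. This definition also covers $s$ unit-speed copies of each machine. Our own algorithms run at most one job on a machine at any time.

We state bounds on the rejected weight for the whole instance. Since our algorithms are online, applying such a bound to the jobs released by time $t$ shows that it also holds at every time $t$.

\medskip\noindent\textbf{Menus.} Until \S\ref{sec:costs} we assume that $\pi_j$ is a step function, given by a finite \emph{menu} $M_j$ of pairs $(\ell,v)$ of positive numbers. The pair $(\ell,v)$ offers value $v$ for a flow-time of at most $\ell$. Thus $\pi_j(F)$ is the largest $v$ such that $(\ell,v)\in M_j$ for some $\ell\ge F$, and is $0$ if there is none.

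\medskip\noindent\textbf{Witnesses.} We compare against something slightly more general than a schedule. An \emph{$s$-witness} consists of a set $J^*$ of jobs, an entry $(\ell_j^*,v_j^*)\in M_j$ for each $j\in J^*$, and rates $x_{ij}(t)\ge0$ for $j\in J^*$, such that
\begin{itemize}
\item[(W1)] $\sum_jx_{ij}(t)\le s$ for all $i$ and $t$;
\item[(W2)] $x_{ij}(t)=0$ unless $t\in[r_j,r_j+\ell^*_j]$ and $p_{ij}<\infty$;
\item[(W3)] $\sum_i\int x_{ij}(t)/p_{ij}\,dt=1$ for all $j\in J^*$;
\item[(W4)] $\sum_i\int x_{ij}(t)\,dt\le s\ell_j^*$ for all $j\in J^*$.
\end{itemize}
Its \emph{value} is $V^*=\sum_{j\in J^*}v_j^*$. A speed-$s$ schedule gives an $s$-witness whose value is the profit of the schedule: keep the jobs that earn positive profit, with the entries that they attain.

\section{Algorithm for General Profits}\label{sec:alg}

The algorithm has parameters $s\ge1$ and $\e$. Set
\[
\delta:=\frac{\e}{8s},\qquad D:=\frac{4}{\delta\e}=\frac{32s}{\e^2}.
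\]
We first describe a background algorithm $\A$, which completes every job that it admits. An admitted job $k$ is assigned to one machine, where it has size $p_k$, and is given a \emph{bid} $b_k>0$. Its \emph{density} $\rho_k:=b_k/p_k$ will be an integer power of $2$. Each machine preemptively runs its pending job of highest density, breaking ties in favor of the job admitted first.

When job $j$ arrives, an \emph{option} for it is a machine $i$ with $p_{ij}<\infty$ together with an entry $(\ell,v)\in M_j$. The bid of this option is the unique number $b$ such that $b/p_{ij}$ is an integer power of $2$ and
\begin{equation}\label{eq:bid}
\frac{\delta v}{2\ell}<b\le\frac{\delta v}{\ell}.
\end{equation}
Among the jobs now pending on machine $i$, let $H$ be those of density at least $b/p_{ij}$, and let $L$ be the rest. Let $q_k$ be the remaining size of job $k$. The \emph{price} of the option is
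\begin{equation}\label{eq:price}
\alpha_j(i,b):=2b\,p_{ij}+\sum_{k\in H}b\,q_k+\sum_{k\in L}p_{ij}\,b_k ,
\end{equation}
and its \emph{surplus} is $v-\alpha_j(i,b)$.

If no option has non-negative surplus, we reject $j$ and put $u_j:=0$. Otherwise we admit $j$ with an option of maximum surplus. We write $(\ell_j,v_j)$, $b_j$ and $\alpha_j$ for the entry, bid and price of that option, and put $u_j:=v_j-\alpha_j\ge0$.

\subsection{The Final Algorithm $\B$}

Algorithm $\B$ copies $\A$, except that it rejects an admitted job $j$ that is still unfinished at time $r_j+D\ell_j$. Such a job is called \emph{late}. It remains in the background schedule, and $\B$ idles whenever $\A$ runs it after its rejection. (The device of idling through a background schedule is from~\cite{GKL18}.)

\section{Analyzing the Algorithm}\label{sec:analysis}

We prove the following statement, from which all our upper bounds follow.

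\begin{theorem}\label{thm:core}
Under $\B$, every job is either rejected on arrival or departs by time $r_j+D\ell_j$. For every $s$-witness of value $V^*$,
\[
\sum_{j\text{ completed by }\B}v_j\;\ge\;(1-\e)\,V^*/s .
\]
\end{theorem}

The first sentence holds by construction. For the second, let $J$ be the set of admitted jobs and let $V:=\sum_{j\in J}v_j$. We show that $V$ is large, and then that little of it is late. In this section, $C_k$ is the completion time of $k$ in $\A$ on the whole instance.

\subsection{Bounding the Prices}

Say that a job $k$ admitted to machine $i$ is \emph{counted} at time $t$ if $r_k\le t<C_k+p_k$. So a job is still counted for $p_k$ time units after it completes. Let $\beta_i(t)$ be the sum of the bids of the jobs on machine $i$ that are counted at time $t$.

\begin{lemma}\label{lem:identity}
$\displaystyle\sum_{j\in J}\alpha_j=\sum_{k\in J}b_k\,(C_k-r_k+p_k)=\sum_i\int\beta_i(t)\,dt$.
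\end{lemma}

\begin{proof}
The second equality is the definition of $\beta_i$. For the first, add the jobs one at a time, and evaluate the middle sum on the schedule that $\A$ would produce if no more jobs came. Admitting $j$ changes nothing before time $r_j$. From then on, its machine runs the pending jobs consecutively in priority order. So $j$ has flow-time $p_j+\sum_{k\in H}q_k$, each job in $L$ is delayed by $p_j$, and no other job is affected. By~\eqref{eq:price}, the sum grows by exactly $\alpha_j$.
\end{proof}

The next lemma applies to all options, including those of jobs that are rejected.

\begin{lemma}\label{lem:price}
For every option of job $j$, with machine $i$ and bid $b$, and every $t\ge r_j$,
\[
\alpha_j(i,b)\;\le\;p_{ij}\,\beta_i(t)+2b\,(t-r_j+p_{ij}).
\]
\end{lemma}

\begin{proof}
Write $p=p_{ij}$, $\rho=b/p$ and $\tau=t-r_j$. We must show that the two sums in~\eqref{eq:price} total at most $p\beta_i(t)+2b\tau$.

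Every job $k\in H\cup L$ contributes at most $p\,b_k$. This is clear for $k\in L$, and for $k\in H$ we have $bq_k=p\rho q_k\le p\rho_kp_k=p\,b_k$. Hence the jobs that are counted at time $t$ contribute at most $p\beta_i(t)$ in total.

Let $U\subseteq H\cup L$ be the jobs that are not counted at time $t$. Each $k\in U$ satisfies $r_j\le C_k$ and $C_k+p_k\le t$. Therefore
\[
\sum_{k\in U}q_k\le\tau,\qquad\text{and}\qquad p_k\le\tau\ \text{ for all }k\in U.
\]
A job in $U\cap H$ contributes $bq_k$. A job in $U\cap L$ that has not been started by time $r_j$ contributes $p\rho_kq_k\le bq_k$. These two kinds of jobs contribute at most $b\tau$ together.

It remains to consider the jobs in $U\cap L$ that have been started. Ties are broken by order of admission, so the machine has at most one started pending job of each density. The densities in $L$ lie in $\{\rho/2,\rho/4,\dots\}$. So these jobs contribute
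\[
\sum_k p\,\rho_kp_k\;\le\;p\,\tau\,(\rho/2+\rho/4+\cdots)\;=\;b\tau.\qedhere
\]
\end{proof}

\subsection{Bounding the Admitted and Late Values}

\begin{lemma}\label{lem:admitted}
For every $s$-witness, $V\ge(1-\e/2)\,V^*/s$.
\end{lemma}

\begin{proof}
Fix $j\in J^*$, a machine $i$ with $p_{ij}<\infty$, and a time $t\in[r_j,r_j+\ell_j^*]$. Whether or not $j$ is admitted, $u_j$ is at least the surplus of the option formed by $i$ and $(\ell_j^*,v_j^*)$. The bid of this option is at most $\delta v_j^*/\ell_j^*$. So Lemma~\ref{lem:price} gives
\[
u_j\;\ge\;v_j^*-p_{ij}\beta_i(t)-2\delta v_j^*\Big(1+\frac{p_{ij}}{\ell_j^*}\Big).
\]
Multiply by $x_{ij}(t)/p_{ij}$, integrate over $t$, and sum over $i$. By (W2)--(W4),
\[
u_j\;\ge\;v_j^*-\sum_i\int\beta_i(t)\,x_{ij}(t)\,dt-2\delta(1+s)\,v_j^* .
\]
Note that $2\delta(1+s)\le\e/2$. Summing over $j\in J^*$, and using (W1) and Lemma~\ref{lem:identity}, we get
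\[
(1-\e/2)\,V^*\;\le\;\sum_{j}u_j+s\sum_i\int\beta_i(t)\,dt\;=\;\sum_{j\in J}(u_j+s\alpha_j)\;\le\;s\sum_{j\in J}(u_j+\alpha_j)\;=\;sV.\qedhere
\]
\end{proof}

\begin{lemma}[Few Late Jobs]\label{lem:late}
The late jobs have total value at most $\e V/2$.
\end{lemma}

\begin{proof}
A late job has $C_j-r_j>D\ell_j$, so~\eqref{eq:bid} gives $b_j(C_j-r_j)>\delta Dv_j/2=2v_j/\e$. On the other hand, Lemma~\ref{lem:identity} and the inequality $\alpha_j\le v_j$ give $\sum_{j\in J}b_j(C_j-r_j)\le V$.
\end{proof}

By the last two lemmas, $\B$ completes value at least $(1-\e/2)^2V^*/s\ge(1-\e)V^*/s$. This proves Theorem~\ref{thm:core}. A job completed by $\B$ has $\pi_j(F_j/D)\ge v_j$. So the case $s=1$ proves the upper bound in Theorem~\ref{thm:profit} for step functions, with $D=32/\e^2$. For these the algorithm runs in polynomial time.

\subsection{Arbitrary Profit and Cost Functions}\label{sec:costs}

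For a general bounded profit function, use the infinite menu $\{(\ell,\pi_j(\ell)):\pi_j(\ell)>0\}$. The supremum of the surpluses is finite but need not be attained. Reject $j$ if this supremum is not positive. Otherwise choose an option whose surplus is at least $1-\e$ times the supremum. The proof of Lemma~\ref{lem:admitted} then holds with $u_j/(1-\e)$ in place of $u_j$, which costs one more factor of $1-\e$. Nothing else changes. Halving $\e$ gives the upper bound in Theorem~\ref{thm:profit} in full.

\begin{corollary}\label{cor:cost}
Let each job have a weight $w_j$ and a non-decreasing cost function $g_j$ with values in $[0,\infty]$. Let $G^*$ be the least cost $\sum_jg_j(F_j)$ of an offline schedule that completes all jobs. For every given $\theta>0$, there is a deterministic online algorithm such that, with $D=O(1/\e^2)$,
\[
\sum_{j\text{ rejected}}w_j+\theta\sum_{j\text{ completed}}g_j(F_j/D)\;\le\;\e W+\theta G^* .
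\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:profit} with $\pi_j=\max\{w_j-\theta g_j,0\}$, so that $\OPT\ge W-\theta G^*$. Every completed job has $\pi_j(F_j/D)>0$, and so it earns exactly $w_j-\theta g_j(F_j/D)$. The sum of these terms is at least $(1-\e)W-\theta G^*$. Rearranging gives the claim.
\end{proof}

Thus an algorithm that knows the single number $\theta=\e W/G^*$ rejects weight at most $2\e W$ and, after the slowdown, pays at most $2G^*$. For hard deadlines no such knowledge is needed. If all deadlines can be met offline, we meet them for a $1-\e$ fraction of the weight after stretching each window by $O(1/\e^2)$.

\section{Exchanging Speed for Rejections}\label{sec:sim}

We do not know $F_j^{\cS}$ when $j$ is released, so we postpone $j$ until $\cS$ has completed it. Different jobs are postponed by different amounts, and their windows may now collide. The next lemma shows that this costs little capacity. It uses the following classical fact~\cite{Horn74}. A preemptive machine of speed $\sigma$ can process given amounts of work within given windows if, for every interval $I$, the total work whose windows lie inside $I$ is at most $\sigma|I|$.

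\begin{lemma}\label{lem:postpone}
Suppose a speed-$s$ schedule completes every job $j$, with flow-time $F_j$, and let $\eta\in(0,1]$. Form a new instance in which $j$ has the same sizes, release time $r_j+F_j$, and the single menu entry $(F_j/\eta,\,w_j)$. The new instance has an $s(1+\eta)$-witness of value $W$.
\end{lemma}

\begin{proof}
Let $y_{ij}=\int x_{ij}(t)\,dt$ be the work that the given schedule does on job $j$ at machine $i$. The new window of $j$ is $I_j=[r_j+F_j,\ r_j+F_j+F_j/\eta]$. Fix a machine $i$ and an interval $[t_0,t_1]$. If $I_j\subseteq[t_0,t_1]$, then $F_j\le\eta(t_1-t_0)$, and so
\[
[r_j,r_j+F_j]\subseteq[t_0-\eta(t_1-t_0),\,t_1].
\]
Hence the amounts $y_{ij}$ of these jobs sum to at most $s(1+\eta)(t_1-t_0)$. By the fact above, machine $i$ at speed $s(1+\eta)$ can do $y_{ij}$ work on each job $j$ within $I_j$.

Doing this on every machine gives (W1) and (W2). The amounts $y_{ij}$ are unchanged, so (W3) holds. Finally, $\sum_iy_{ij}\le sF_j$ implies (W4).
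\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Let $\eta=\e/2$, and simulate $\cS$ on all arriving jobs. When $\cS$ completes $j$, submit $j$ to $\B$ with the single entry $(F_j^{\cS}/\eta,\,w_j)$. Run $\B$ with the parameters $s(1+\eta)$ and $\eta$ in place of $s$ and $\e$. Its slowdown is $D'=32s(1+\eta)/\eta^2\le192s/\e^2$.

By Lemma~\ref{lem:postpone} and Theorem~\ref{thm:core}, the completed weight is at least
\[
\frac{1-\eta}{s(1+\eta)}\,W\;\ge\;\frac{1-\e}{s}\,W .
\]
Every job has $R_j\le F_j^{\cS}+D'F_j^{\cS}/\eta\le(385s/\e^3)\,F_j^{\cS}$.
\end{proof}

To see that $1/s$ is optimal, release $n$ jobs of unit size and weight on one machine, at intervals of length $1/s$. At speed $s$ each has flow-time $1/s$. A unit-speed schedule with response times at most $D/s$ completes at most $(n+D)/s$ of them.

\subsection{Extension to Broadcast Scheduling}

Menus let us carry out the exchange even when one task serves many requests. In broadcast scheduling, weighted requests arrive for pages of unit size. A transmission of a page serves all waiting requests for it that arrived before the transmission began. At speed $s$, a transmission takes time $1/s$.

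\begin{theorem}
Every online speed-$s$ broadcast algorithm $\cS$ can be simulated online at unit speed so that requests of total weight at least $(1-\e)W/s$ are served, and $R_j\le O(s^2/\e^2)\,F_j^{\cS}$ for every request $j$.
\end{theorem}

\begin{proof}
For each transmission of $\cS$, ending at time $c$ say, submit a unit job to $\B$ at time $\lceil c\rceil$. Its menu has an entry $(2sF_j^{\cS},v)$ for each request $j$ that the transmission serves. Here $v$ is the total weight of the requests $k$ served by it that have $F_k^{\cS}\ge F_j^{\cS}$.

For a witness, choose the entry with the smallest $F_j^{\cS}$, and process the job at rate $s$ during $[c+1,c+1+1/s]$. These intervals do not overlap. Each lies in its job's window, because $2sF_j^{\cS}\ge2$. So we have an $s$-witness of value $W$.

Transmit the page when $\B$ runs the job. Sizes are $1$ and release times are integers, so $\A$ never preempts. The requests that contribute to the entry chosen by $\B$ depart together with the job, and the others are rejected at time $\lceil c\rceil$. In both cases $R_k\le F_k^{\cS}+1+2DsF_k^{\cS}$, and $1\le sF_k^{\cS}$. Theorem~\ref{thm:core} bounds the weight served.
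\end{proof}

For instance, the $(1+\e)$-speed constant-competitive algorithm of~\cite{IM12} for average flow-time in broadcast scheduling transfers to the rejection model.

\section{Removing Preemption}\label{sec:np}

We now prove Theorem~\ref{thm:np}. Let $\eta=\e/3$. First multiply all sizes by $1+\eta$. For the inflated sizes, $\cS$ is an algorithm of speed $s(1+\eta)$. Applying Theorem~\ref{thm:sim} with accuracy $\eta$ gives a preemptive non-migratory schedule $\cP$ for the inflated sizes. It completes weight at least $\frac{1-\eta}{s(1+\eta)}W$, and its response times $f_j$ satisfy $f_j\le D_0F_j^{\cS}$ with $D_0=O(s/\e^3)$.

We run $\cP$ in the background. When $\cP$ rejects a job, so do we. When $\cP$ completes job $j$ on machine $i$, we \emph{hand} $j$ to the real machine $i$, where it has its true size $p_j\le f_j$. Each real machine receives at most one job at any instant. At each instant it takes the following steps in order.
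\begin{enumerate}
\item If the running job has finished, it departs.
\item Suppose a job $j$ is handed over while a job $k$ is running. Add $w_j$ to a counter for $k$, which starts at $0$. If the counter now exceeds $w_k/\eta$, reject $k$. Otherwise set $\phi(j):=k$. In all other cases, including jobs that are never handed over, set $\phi(j):=j$. The \emph{level} of a job handed over is $\lambda_j:=\max\{f_j,f_{\phi(j)}\}$.
\item If the machine is free and some job is waiting, start a waiting job of least level.
\end{enumerate}

Each job is added to at most one counter. So step~2 rejects at most an $\eta$-fraction of the weight handed over, and we complete weight at least
\[
\frac{(1-\eta)^2}{s(1+\eta)}\,W\;\ge\;\frac{1-\e}{s}\,W.
\]
The rule also ensures that, for every job $k$,
\begin{equation}\label{eq:phi}
\sum_{j\ne k:\ \phi(j)=k}w_j\;\le\;w_k/\eta .
\end{equation}

\begin{lemma}\label{lem:busy}
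Every job $j$ that is handed over has $R_j\le4\lambda_j/\eta$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_j$, and let $t_1$ be the departure time of $j$. Call a job on $j$'s machine \emph{low} if its level is at most $\lambda$. To each low job associate the closed interval from its hand-over to its departure. Take the union of these intervals, and let $t_0$ be the left endpoint of the component that contains $j$'s interval.

Some low job $j_0$ is handed over at $t_0$. Just after step~2 at that time, the machine is either free or is running $\phi(j_0)$, whose size is at most $f_{\phi(j_0)}\le\lambda$. Throughout $[t_0,t_1)$ some low job is waiting or running. So the machine is busy, and it starts only low jobs, all of which were handed over during $[t_0,t_1]$.

Each such job $k$ has $f_k\le\lambda$. Hence $\cP$ spent $(1+\eta)p_k$ time on it, on this machine, within $[t_0-\lambda,t_1]$. With $T=t_1-t_0$ we obtain
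\[
T\;\le\;\lambda+\frac{T+\lambda}{1+\eta},\qquad\text{and so}\qquad T\le\frac{(2+\eta)\lambda}{\eta}\le\frac{3\lambda}{\eta}.
\]
Job $j$ was handed over at time $r_j+f_j\ge t_0$. Therefore $R_j\le f_j+T\le4\lambda/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Let $D=4D_0/\eta=O(s/\e^4)$. Jobs rejected by $\cP$ have $R_j=f_j$, and Lemma~\ref{lem:busy} covers the others. So every job satisfies
\[
R_j\;\le\;D\cdot\max\{F_j^{\cS},F_{\phi(j)}^{\cS}\}.
\]
If $R_j>D\tau$, then $j$ or $\phi(j)$ has flow-time more than $\tau$ in $\cS$. By~\eqref{eq:phi}, such jobs $j$ have total weight at most $(1+1/\eta)\sum_{k:F_k^{\cS}>\tau}w_k$. This is the first inequality. The second follows because~\eqref{eq:phi} implies $w_j\le w_{\phi(j)}/\eta$.
\end{proof}

Integrating the tail bound against $p\tau^{p-1}d\tau$ gives
\[
\Big(\sum_jw_jR_j^p\Big)^{1/p}\;\le\;O\big(D/\e^{1/p}\big)\Big(\sum_jw_j(F_j^{\cS})^p\Big)^{1/p}.
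\]
Anand, Garg and Kumar~\cite{AGK12} give a $(1+\e)$-speed $p/\e^{O(1)}$-competitive algorithm for this norm on unrelated machines. Taking it as $\cS$ yields the non-preemptive result stated in the introduction.

\section{Lower Bounds}

\subsection{The Slowdown Is Optimal}

We prove the lower bound in Theorem~\ref{thm:profit}. The idea is to let the value of machine time follow a martingale. An offline schedule gains by looking one step ahead, while an online algorithm gains nothing by waiting. Increasing the slowdown only helps the algorithm, so at the cost of a factor of $4$ we may assume that $D$ is a perfect square.

\begin{theorem}
Let $D$ be a positive perfect square. There is a distribution over single-machine instances with one-entry menus on which every online algorithm with slowdown $D$ has expected profit at most $\big(1-\frac1{41\sqrt D}\big)\,\mathbb E[\OPT]$.
\end{theorem}

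\begin{proof}
Divide time into slots $[t,t+1)$ for $t=0,\dots,4D-1$. Let $\eta=1/(4\sqrt D)$ and $X_0=1/2$. For $h=0,\dots,D-1$, if $X_{2h}\notin\{0,1\}$, let $X_{2h+1}=X_{2h}\pm\eta$ with a uniformly random sign. At all other steps let $X_{t+1}=X_t$. This is a martingale with values in $[0,1]$. Write $X_\infty$ for its last value.

Let $N=128D^2$. There are two kinds of jobs.
\begin{itemize}
\item For $h=0,\dots,D-1$, a \emph{long} job of size $1$ with entry $(2,1)$ is released at time $2h$.
\item In each slot $t$ with $X_t>0$, a \emph{short} job of size $1/N$ with entry $(1/N,\,X_t/N)$ is released at each time $t+a/N$, for $a=0,\dots,N-D$.
\end{itemize}
Even with slowdown $D$, a short job earns profit only if it is processed within its own slot. A long job earns profit only if it finishes by time $4D$.

Offline, run long job $h$ in whichever of the slots $2h$ and $2h+1$ has the smaller $X$-value. In all other slots, run the short jobs as they are released. The short jobs of slot $t$ are worth at least $X_t-D/N$, so
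\[
\OPT\;\ge\;D+\sum_tX_t-\sum_h\min\{X_{2h},X_{2h+1}\}-\frac1{32}.
\]
We have $\mathbb E[(X_t-1/2)^2]\le D\eta^2=1/16$, and so $\Pr[X_t\in\{0,1\}]\le1/4$. Hence each minimum has expectation at most $1/2-3\eta/8$. It follows that
\[
\mathbb E[\OPT]\;\ge\;D+2D-\frac D2+\frac{3\sqrt D}{32}-\frac1{32}\;\ge\;\frac{5D}2+\frac{\sqrt D}{16}.
\]

Now consider an online algorithm, and let $y_{ht}$ be the time it spends on long job $h$ in slot $t$. Then $\sum_ty_{ht}\le1$, and the profit is at most
\[
\sum_tX_t\Big(1-\sum_hy_{ht}\Big)+\sum_{h,t}y_{ht}\;=\;\sum_tX_t+\sum_{h,t}y_{ht}(1-X_t).
\]
The quantity $y_{ht}$ is determined by $X_0,\dots,X_t$ and the algorithm's coins. The martingale property therefore gives, for each $h$,
\[
\mathbb E\Big[\sum_ty_{ht}(1-X_t)\Big]=\mathbb E\Big[(1-X_\infty)\sum_ty_{ht}\Big]\le\frac12 .
\]
So the expected profit is at most $2D+D/2$. Its ratio to $\mathbb E[\OPT]$ is at most $1-1/(40\sqrt D+1)$.
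\end{proof}

\subsection{No Job-by-Job Simulation without Preemption}

\begin{theorem}\label{thm:nplb}
For all positive integers $D$ and $K$, there is a single-machine instance with the following properties. A preemptive unit-speed online algorithm achieves $F_j\le2p_j$ for every job. In every non-preemptive unit-speed schedule, the jobs completed with $F_j\le2Dp_j$ have total weight at most $5W/K$.
\end{theorem}

\begin{proof}
Let $N\ge\max\{4,DK\}$ be even. The only block of depth $0$ is $[0,1]$. For $k=0,\dots,K-1$, split each depth-$k$ block into $N$ equal \emph{windows}. At the start of each window release a depth-$k$ job whose size is half the window's length. Split each window into $2N$ equal \emph{cells}, and make every second cell a block of depth $k+1$. The jobs of each depth have equal weights that sum to $1$, so $W=K$.

Each job can be processed in those cells of its window that are not blocks. So the deadlines $r_j+2p_j$ can all be met, and the online earliest-deadline-first rule meets them.

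Let $\mu$ be the uniform probability measure on the union of the depth-$K$ blocks. By symmetry, the window of a job $j$ has measure $w_j$. If $j$ has depth $k$, then every block of depth $k+1$ has measure $w_j/N$.

Suppose a depth-$k$ job $j$ is not among the last $D$ jobs of its block, and is completed non-preemptively with $F_j\le2Dp_j$. Then it runs in an interval that lies inside its block and has the length of $N$ cells. This interval contains at least $N/2-1\ge N/4$ blocks of depth $k+1$, so its measure is at least $w_j/4$. The intervals of different jobs do not overlap, so all such jobs together weigh at most $4$. The last $D$ jobs of all blocks together weigh $KD/N\le1$.
\end{proof}

\section{Conclusion}

On unrelated machines, every online guarantee obtained with speed $1+\e$ can be obtained with rejections, job by job and up to a constant factor. With a slowdown of $\Theta(1/\e^2)$, one can even come within $1-\e$ of the offline optimum for arbitrary profits. We have not shown that the exponents in Theorems~\ref{thm:sim} and~\ref{thm:np} are optimal. Our simulation also needs to know job sizes, even when $\cS$ does not. It would be interesting to find a general simulation that preserves non-clairvoyance.

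\end{document}
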